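\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lie}{\mathfrak{L}}
\newcommand{\hh}{\mathsf{h}}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imaginary}{Im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hess}{Hess}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We study the boundary value problem for geodesics of positive Lagrangians in an almost Calabi-Yau manifold of any dimension, with no assumption on symmetry or topology. We show that a smooth geodesic persists in every class $C^k$ under perturbation of its endpoints, with linear bounds, if and only if its Hamiltonian has no critical point with indefinite Hessian. This applies to all geodesics of matching cycles in Milnor fibers, and to constant geodesics. Two Lagrangians at a small distance $\epsilon$ from a given one are connected by a geodesic with about $1/\epsilon$ derivatives, and in dimension at least two this order is optimal. In particular, in these dimensions no Hamiltonian isotopy class is connected by smooth geodesics. In dimension two, even $C^2$ geodesics fail to exist for an open set of endpoints.
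\end{abstract}

\title{Geodesics of positive Lagrangians without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(X,\omega,J,\Omega)$ be an almost Calabi-Yau manifold of complex dimension $n$, and let $L$ be a closed connected $n$-manifold. A Lagrangian $\Lambda\subset X$ diffeomorphic to $L$ is \emph{positive} if $\real\Omega$ restricts to a volume form on it. Let $\mathcal O$ be a Hamiltonian isotopy class of positive Lagrangians, the isotopies being through positive Lagrangians. Solomon \cite{S1,S2} equipped $\mathcal O$ with the Riemannian metric
\[
\Upsilon(h,k)=\int_\Lambda hk\real\Omega
\]
and studied its geodesics. The velocity of a geodesic is described by a single function $h$ on $L$, its \emph{Hamiltonian}. The basic question is whether two given points of $\mathcal O$ are connected by a geodesic.

Solomon and Yuval \cite[Theorem 1.2]{SY1} gave a positive answer for matching cycles, that is, $O_n(\R)$ invariant Lagrangian spheres in the Milnor fibers
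\[
M^n=\{z_1^2+\dots+z_n^2=P(\zeta)\}\subset\C^{n+1},\qquad n\geq2,
\]
where $P$ is a polynomial with simple zeros. They later showed that a geodesic between two spheres meeting transversally at exactly two points persists under perturbation of the endpoints \cite{SY2}, and that $C^{1,1}$ regularity persists as well \cite{SY3}. To our knowledge, these are the only known classical solutions of the boundary value problem for closed Lagrangians without symmetry when $n\geq 2$. Weak solutions for graphs were constructed in \cite{RS,Xu,De}.

This paper removes the restrictions on topology and on intersection points. Let $(\Gamma_t)_{t\in[0,1]}$ be a smooth geodesic, and fix Weinstein neighborhoods of the $\Gamma_t$ as in Section~\ref{potentials}. We say a Lagrangian is \emph{$\epsilon$-close} to $\Gamma_t$ if it is the graph of $df$ for a smooth function $f$ with $\|f\|_{C^{n+12}}\leq\epsilon$. A \emph{saddle} of a geodesic is a critical point of its Hamiltonian, possibly degenerate, at which the Hessian takes both signs. Our main results are the following.

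\begin{thm}\label{main}
Let $(\Gamma_t)$ be a smooth geodesic without saddles. For every $k\geq2$ there is $\epsilon>0$ such that the following hold whenever $\Lambda_0,\Lambda_1$ are $\epsilon$-close to $\Gamma_0,\Gamma_1$ respectively.
\begin{enumerate}[label=(\alph*)]
\item\label{maina} There is a $C^k$ geodesic connecting $\Lambda_0$ and $\Lambda_1$. It is the only $C^2$ geodesic with these endpoints that stays in a fixed $C^1$ neighborhood of $(\Gamma_t)$.
\item\label{mainb} If this geodesic has no saddles, it is $C^\infty$. This is the case if $\Lambda_0\cap\Lambda_1$ consists of two points.
\end{enumerate}
\end{thm}

\begin{cor}\label{milnor}
Let $n\geq2$, and let $\Gamma_0,\Gamma_1\subset M^n$ be matching cycles that are isotopic through positive matching cycles. For every $k$ there is $\epsilon>0$ such that any two Lagrangians $\epsilon$-close to $\Gamma_0,\Gamma_1$, invariant or not, are connected by a $C^k$ geodesic. If they meet at exactly two points, the geodesic is smooth.
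\end{cor}

The hypothesis of Theorem~\ref{main} is the exact one. Call $(\Gamma_t)$ \emph{stable} if for every $k$ there are $m$ and $C$ such that, for $f=(f_0,f_1)$ small in $C^m$, the graphs of $df_0$ and $df_1$ are connected by a geodesic whose potential $u$ (see Section~\ref{potentials}) satisfies $\|u\|_{C^k}\leq C\|f\|_{C^m}$.

\begin{thm}\label{stable}
A smooth geodesic is stable if and only if it has no saddles.
\end{thm}

A constant geodesic has no saddles, so Theorem~\ref{main} applies near every point of every class $\mathcal O$. In this case we determine the order of the optimal regularity.

\begin{thm}\label{sharp}
For every $\Lambda\in\mathcal O$ there are $c,C>0$ such that the following hold for all small $\epsilon>0$.
\begin{enumerate}[label=(\alph*)]
\item\label{sharpa} Any two Lagrangians $\epsilon$-close to $\Lambda$ are connected by a geodesic of class $C^{\lfloor c/\epsilon\rfloor}$.
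\item\label{sharpb} If $n\geq2$, there is a Lagrangian $\epsilon$-close to $\Lambda$ that is not connected to $\Lambda$ by any geodesic of class $C^{\lceil C/\epsilon\rceil}$.
\end{enumerate}
\end{thm}

Part~\ref{sharpb} concerns all geodesics, not only those staying near $\Lambda$. So the statement of \cite[Theorem 1.2]{SY1} is false without symmetry, in the Milnor fibers and everywhere else.

\begin{cor}
If $n\geq2$, every class $\mathcal O$ contains two Lagrangians that are not connected by a smooth geodesic.
\end{cor}

For surfaces, distant endpoints can fail to have any classical geodesic at all.

\begin{thm}\label{surface}
Let $n=2$ and $\Lambda\in\mathcal O$. There is a nonempty open set of Lagrangians in $\mathcal O$ that are not connected to $\Lambda$ by any $C^2$ geodesic.
\end{thm}

The perturbation theorems of \cite{SY2,SY3} allow a less regular initial geodesic and a weaker topology on the endpoints than ours. In return, Theorem~\ref{main} allows any $L$ and any intersection pattern, and in their two point setting it gives $C^\infty$ in place of $C^{1,1}$, an improvement anticipated in \cite[Section 1.3]{SY3}. We do not decide whether Theorem~\ref{surface} holds for $n\geq3$, or whether $\Upsilon$ induces a nondegenerate distance on $\mathcal O$; for the latter see \cite{SYa}.

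Our results have precedents in the space of K\"ahler potentials. Chen, Feldman and Hu \cite{CFH} connected nearby potentials by $C^k$ geodesics using holomorphic disks, and Hu \cite{Hu} showed that one cannot take $k=\infty$. Obstructions at a fixed point of a geodesic go back to Lempert-Vivas \cite{LV} and Darvas-Lempert \cite{DL}, and Darvas \cite{Da} used Morse theory to produce the fixed point. We use these ideas in Sections~\ref{resonance} and~\ref{surfaces}. Our existence proof uses neither holomorphic disks nor the cylinders of \cite{SY2}. It rests on elliptic regularization and energy estimates in the tradition of Kohn-Nirenberg \cite{KN} and Moser \cite{Mo}, carried out in a metric adapted to the Hamiltonian.

In Section~\ref{background} we write the geodesic equation in terms of a potential. In Section~\ref{jacobi} we linearize it, and in Section~\ref{adapted} we construct the adapted metrics. Section~\ref{apriori} contains the a priori estimate. The existence statements are proved in Section~\ref{existence}, and Theorem~\ref{stable} in Section~\ref{saddles}. Section~\ref{barrier} confines arbitrary geodesics by a barrier, which is used in Sections~\ref{resonance}-\ref{surfaces} to prove the nonexistence statements.

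\section{Background}\label{background}

\subsection{Lagrangian paths and geodesics}

We recall the definitions of \cite{S1,S2} in a form suited to finite regularity. Write $\beta=\real\Omega$ and $Q=[0,1]\times L$, with points $(t,x)$. Let $\iota:Q\to X$ be a $C^k$ map, $k\geq2$, such that each $\iota_t$ embeds $L$ as a positive Lagrangian $\Lambda_t$. The kernel of $\iota^*\beta$ is spanned by a unique vector field $Z=\partial_t+w$ with $w$ tangent to $L$. Since $\beta$ is closed, $Z$ preserves the volume form $\nu=dt\wedge\iota^*\beta$.

\begin{dfn}
The path $(\Lambda_t)$ is a \emph{$C^k$ geodesic} if there is a $C^1$ function $\hh$ on $Q$ with
\[
\iota^*\omega=dt\wedge d\hh,\qquad Z\hh=0.
\]
\end{dfn}

These equations imply that $\hh$ is $C^k$. Composing $\iota$ with the flow of $Z$ gives the \emph{horizontal lift} $\Psi$. It satisfies
\begin{equation}\label{hor}
\Psi^*\omega=dt\wedge dh,\qquad\Psi^*\beta=\mu,
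\end{equation}
where the Hamiltonian $h=\hh|_{t=0}$ and the volume form $\mu$ are pulled back from $L$.

On a positive Lagrangian, $\Omega$ is a positive multiple of $e^{i\theta}\vol$ with $|\theta|<\pi/2$ \cite{HL}. For any path with $\iota^*\omega=dt\wedge d\hh$ we have
\begin{equation}\label{velocity}
d\iota(Z)=-(\tan\theta+J)\operatorname{grad}\hh,
\end{equation}
the gradient being taken on $\Lambda_t$ in the induced metric. Indeed, $\omega$ determines the normal component, and the tangential component is fixed by the fact that $(\tan\theta+i)e^{i\theta}$ is imaginary. Hence a critical point $q$ of the Hamiltonian of a geodesic is stationary: $\Psi_t(q)$ is independent of $t$, and so lies in $\Lambda_0\cap\Lambda_1$.

\subsection{Potentials}\label{potentials}

Let $(\Gamma_t)$ be a smooth geodesic. Extend its horizontal lift to a smooth family of symplectic embeddings $\Phi_t$ of a disk bundle in $(T^*L,d\xi\wedge dx)$. We take the fibers tangent along $\Gamma_t$ to the Lagrangian complement $(\tan\theta+J)T\Gamma_t$, and if the geodesic is constant we take $\Phi_t$ constant. By \eqref{hor},
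\[
\Phi^*\omega=d\xi\wedge dx+dt\wedge dH,
\]
where $H(t,x,0)=h(x)$. In the constant case $H=0$.

A function $u$ on $Q$ determines the path $\iota(t,x)=\Phi_t(x,d_xu)$. Fix $\epsilon_*>0$ such that this is a path of positive Lagrangians whenever the first two $x$-derivatives of $u$ are bounded by $\epsilon_*$. Only such $u$ are considered. We have $\iota^*\omega=dt\wedge d\hh$ with $\hh=u_t+H(t,x,d_xu)$. Set
\begin{equation}\label{F}
\F(u)=Z\hh=u_{tt}-G(t,x,U),\qquad U=(\partial_xu,\partial_x^2u,\partial_xu_t).
\end{equation}
Here $G$ is smooth and $G(t,x,0)=0$. A solution of $\F(u)=0$ of class $C^{k+1}$ gives a $C^k$ geodesic. Conversely, a $C^2$ geodesic of such graphs, from the graph of $df_0$ to that of $df_1$, arises from a $C^2$ solution of
\begin{equation}\label{bvp}
\F(u)=0,\qquad u(0,\cdot)=f_0,\quad u(1,\cdot)=f_1.
\end{equation}
Indeed, the graphs determine $u$ up to a function of $t$, and \eqref{bvp} fixes this function. We call $u$ the \emph{potential} of the geodesic. We abbreviate $|u|_7=\|u\|_{C^7(Q)}$.

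\section{The linearized equation}

\subsection{The Jacobi operator}\label{jacobi}

Fix vector fields $Y_i$ that span $TL$ at every point. Divergences are taken with respect to $\nu$. The following is a version of the curvature formula of \cite{S2}.

\begin{lemma}\label{linearization}
The linearization of $\F$ at a smooth $u$ is
\[
\mathcal L_uv=\sum_{a=0}^\ell\dv\big((\sigma_av)\sigma_a\big)-b\big(d_xv,d_x\F(u)\big).
\]
Here $\sigma_0=Z$, and for $a\geq1$ we have $\sigma_a=i_{d_x\hh}\pi_a$ with $\pi_a$ a bivector field tangent to $L$. The tensors $b,\pi_a$ are smooth functions of $(t,x,\partial_xu,\partial_x^2u)$, and in the induced metric
\begin{equation}\label{symbol}
\sum_{a\geq1}\xi(\sigma_a)^2=\sec^2\theta\,|d_x\hh\wedge\xi|^2,\qquad\xi\in T^*L.
\end{equation}
\end{lemma}

\begin{proof}
Consider the family $u+sv$ and the corresponding map $\iota(s,t,x)$. Then $\iota^*\omega=dt\wedge d\hh+ds\wedge dv$. Let $W=\partial_s+w'$ be the analog of $Z$ in the direction of $s$. By \eqref{velocity}, $d\iota(W)=-(\tan\theta+J)\operatorname{grad}v$. So $\iota^*\omega(W,Z)=0$, which says that $W\hh=Zv$. Therefore
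\[
\partial_s\F=WZ\hh-w'\F=Z^2v+[W,Z]\hh-w'\F.
\]
We have $Z^2v=\dv((Zv)Z)$. The field $w'$ is linear in $d_xv$, and this defines $b$.

Let $\mu$ and $\alpha$ be the restrictions of $\iota^*\beta$ and $\iota^*\beta(W,Z,\cdot)$ to a copy of $L$. The forms $i_W\iota^*\beta$ and $i_Z\iota^*\beta$ vanish on each such copy, and $[W,Z]$ is tangent to it. So $d\beta=0$ gives $i_{[W,Z]}\mu=d\alpha$, and
\[
([W,Z]\hh)\mu=d\hh\wedge d\alpha=-d(d\hh\wedge\alpha).
\]
Since $(\tan\theta+i)^2=-e^{-2i\theta}\sec^2\theta$, we have $\alpha=-\sec^2\theta\,\mu(\operatorname{grad}v,\operatorname{grad}\hh,\cdot)$. Hence
\[
[W,Z]\hh=\dv\Big(\sec^2\theta\big(|d_x\hh|^2\operatorname{grad}v-\langle d_x\hh,d_xv\rangle\operatorname{grad}\hh\big)\Big).
\]
Use the induced metric to regard $A=\sum Y_i\otimes Y_i$ as a positive endomorphism, and put $E_i=A^{-1/2}Y_i$. Then $\sum E_i\otimes E_i$ is the dual metric. The bivectors $\sec\theta\,E_i\wedge E_j$, $i<j$, are the required $\pi_a$.
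\end{proof}

For $\delta\geq0$ put $\F_\delta(u)=\F(u)+\delta^2\sum Y_i^2u$. By \eqref{symbol}, this operator is elliptic for $\delta>0$ and degenerate elliptic for $\delta=0$.

\begin{lemma}\label{maxprinciple}
If $u,u'$ are $C^2$ solutions of $\F_\delta=0$, then $u-u'$ attains its maximum and minimum on $\partial Q$. The same holds for $C^2$ solutions of $\mathcal L_0v=0$.
\end{lemma}

\begin{proof}
The difference $v=u-u'$ is annihilated by the average of the linearizations along the segment from $u'$ to $u$. This operator has nonnegative symbol and no term of order zero, and by \eqref{F} it sends $t^2$ to $2$. So $\pm v+\eta t^2$ has no interior maximum for $\eta>0$. Let $\eta\to0$.
\end{proof}

\subsection{Adapted metrics}\label{adapted}

Let $g=(g_t)$ be a family of metrics on $L$. Let $\sigma$ be a vector field on $Q$ that is tangent to $L$, or is $\partial_t$ plus such a field. Then $\sigma$ acts by the Lie derivative $\Lie_\sigma$ on time dependent tensors on $L$. Define a symmetric endomorphism $S_\sigma$ of $T^*L$ by
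\[
\langle S_\sigma\xi,\zeta\rangle_g=-\tfrac12(\Lie_\sigma g^{-1})(\xi,\zeta),
\]
and extend it to covariant tensors as a derivation. Then $D_\sigma=\Lie_\sigma-S_\sigma$ is compatible with $g$:
\[
\sigma\langle T,T'\rangle=\langle D_\sigma T,T'\rangle+\langle T,D_\sigma T'\rangle.
\]
For $\sigma=\sigma_a$ we write $\Lie_a,S_a,D_a$. For a covariant tensor $T$, let $I(T)$ be the sum of $|i_{\sigma_a}T|^2$ over $1\leq a\leq\ell$ and over all slots of $T$.

\begin{dfn}
The function $u$ is \emph{$k$-controlled} by $(g,K)$ if, at every point of $Q$, every covariant tensor $T$ of rank at most $k$ satisfies
\[
\sum_{a=0}^\ell|S_aT|^2\leq|T|^2+K\,I(T).
\]
\end{dfn}

\begin{prop}\label{control}
Let $u\in C^7(Q)$ be the potential of a geodesic without saddles. For every $k$ there are a smooth family of metrics $g$ and a constant $K$ such that all functions in a $C^7$ neighborhood of $u$ are $k$-controlled by $(g,K)$.
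\end{prop}

\begin{proof}
Use the flow of $Z$, which is $C^5$, to arrange that $Z=\partial_t$ and $\hh=h$. For $a\geq1$, the common annihilator of the $\sigma_a$ at $x$ is
\[
\Sigma_x=\{\xi\in T_x^*L\mid dh\wedge\xi=0\}.
\]
It is the line spanned by $dh$ at a regular point, and the whole fiber at a critical point. Given $\eta>0$, we construct in three steps a time independent $C^2$ metric $g$ such that
\begin{equation}\label{stretch}
|S_a\xi|\leq\eta|\xi|,\qquad\xi\in\Sigma_x,\quad a\geq1.
\end{equation}
Below, $\sigma=i_{dh}\pi$ is any one of the $\sigma_a$, $a\geq 1$, and all bounds are uniform in $t$ and $a$. Note that $\sigma h=0$, so $\Lie_\sigma dh=0$.

\emph{The critical set.} Fix a metric $g_0$, and let $A$ be the Hessian of $h$, regarded as an endomorphism. For $\lambda>0$ put $B=(A^2+\lambda^2)^{1/2}$ and $g_1=g_0(B\cdot,\cdot)$. At a critical point, $\sigma$ vanishes and its linearization is $\pm\pi A$, with $\pi$ skew. There are no saddles, so $B=\pm A+E$ with $0\leq E\leq\lambda$. Thus, up to sign,
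\[
\Lie_\sigma g_1=B\pi A-A\pi B=E\pi A-A\pi E.
\]
Its operator norm with respect to $g_1$ is at most
\[
2|B^{-1/2}E|\,|\pi|\,|AB^{-1/2}|\leq2\sqrt\lambda\,|\pi|\,|A|^{1/2}.
\]
Choose $\lambda$ so that this is less than $\eta$. By compactness, there is $r>0$ such that $|\Lie_\sigma g_1|_{g_1}\leq\eta$ wherever $|dh|_{g_1}\leq r$.

\emph{The regular set.} Put $\rho=\log|dh|_{g_1}$. Where $\rho\leq\log r$ we have $|2\sigma\rho|\leq\eta$. Choose a smooth function $\chi$ with $0\leq\chi'\leq1$ that is constant near $-\infty$ and satisfies $\chi'=1$ on $[\log r,\infty)$. Put $g_2=e^{2\chi(\rho)}g_1$. At regular points,
\[
\frac{(\Lie_\sigma g_2^{-1})(dh,dh)}{|dh|^2_{g_2}}=2\big(1-\chi'(\rho)\big)\sigma\rho.
\]
Near critical points, $g_2$ is a constant multiple of $g_1$. So at every point,
\begin{equation}\label{onsigma}
|(\Lie_\sigma g_2^{-1})(\xi,\zeta)|\leq\eta|\xi|_{g_2}|\zeta|_{g_2},\qquad\xi,\zeta\in\Sigma_x.
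\end{equation}

\emph{Shrinking the level sets.} This step is modeled on Cheeger's deformation \cite{Ch}. Let $\gamma(\xi,\xi)=|dh\wedge\xi|^2_{g_0}$ and $g^{-1}=g_2^{-1}+M\gamma$. For $\xi\in\Sigma_x$, both $\gamma(\xi,\cdot)$ and $(\Lie_\sigma\gamma)(\xi,\cdot)$ vanish. At regular points this follows by differentiating $\gamma(dh,\cdot)=0$, and at critical points $\gamma$ vanishes to second order. Suppose \eqref{stretch} fails for a sequence $M_j\to\infty$. Then there are $\xi_j\in\Sigma_{x_j}$ and $\zeta_j$ with
\[
|\xi_j|_{g_2}=1,\qquad|\zeta_j|_{g_2}^2+M_j\gamma(\zeta_j,\zeta_j)\leq1,\qquad|(\Lie_\sigma g_2^{-1})(\xi_j,\zeta_j)|\geq2\eta.
\]
A subsequential limit contradicts \eqref{onsigma}. This proves \eqref{stretch}.

Now $S_0=0$. A tensor $T$ of rank $j\leq k$ with $I(T)=0$ lies in $\Sigma_x^{\otimes j}$, so $|S_aT|\leq k\eta|T|$. For small $\eta$, such tensors satisfy $\sum|S_aT|^2\leq\frac14|T|^2$. By compactness there is $K$ with
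\[
\sum|S_aT|^2\leq\tfrac12|T|^2+K\,I(T)
\]
for all $T$ of rank at most $k$. With $1$ in place of $\frac12$, this inequality survives $C^1$ small changes of $g$ and the $\sigma_a$. Return to the original coordinates and approximate $g$ by a smooth family.
\end{proof}

\subsection{The a priori estimate}\label{apriori}

\begin{prop}\label{estimate}
Let $m\geq8$ and $k=m+n+2$, let $g$ be a smooth family of metrics, and let $K\geq0$. There is $\delta_0>0$ with the following property. Let $0<\delta\leq\delta_0$, and let $u$ be a smooth solution of $\F_\delta(u)=0$ with boundary values $f=(f_0,f_1)$. Suppose $|u|_7\leq\epsilon_*$ and $u$ is $k$-controlled by $(g,K)$. Then
\[
\|u\|_{C^m(Q)}\leq C\|f\|_{C^{k+2}},
\]
where $C$ depends on $m,g,K$ and an upper bound for $\|f\|_{C^{k+2}}$, but not on $u$ or $\delta$.
\end{prop}

\begin{proof}
Append the fields $\delta Y_i$ to the list of the $\sigma_a$, and put $\kappa_a=\dv\sigma_a$. By Lemma~\ref{linearization}, the linearization of $\F_\delta$ at $u$ is
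\[
\mathcal L=\sum_a(\sigma_a+\kappa_a)\sigma_a+e,
\]
where $e$ is a vector field tangent to $L$. Since $\F(u)=-\delta^2\sum Y_i^2u$, we have $\|e\|_{C^1}\leq C\delta^2$.

Let $\nabla$ be the Levi-Civita connection of $g_t$ on $L$, and let $\|\cdot\|$ be the norm of $L^2(Q,\nu)$. Put
\[
v=u-(1-t)f_0-tf_1,\qquad N=\|f\|_{C^{k+2}},\qquad
E_j=\sum_{i\leq j}\Big(\|\nabla^iv\|+\sum_a\|\Lie_a\nabla^iv\|\Big).
\]
Because $\sigma_0=\partial_t+w$, the quantity $E_j+N$ bounds $u$ in $L^2_tH^j_x$ and $u_t$ in $L^2_tH^{j-1}_x$. Fix $5\leq j\leq k$ and write $T=\nabla^jv$.

\emph{Step 1.} We claim that
\begin{equation}\label{step1}
\Big\|\sum_a(\Lie_a+\kappa_a)\Lie_aT+\Lie_eT\Big\|\leq C(E_{j-1}+N).
\end{equation}
Call a linear differential operator on functions $\phi$ \emph{negligible} if it involves only $x$-derivatives of $\phi$ of order at most $j-1$ and of $\phi_t$ of order at most $j-2$. No bound on its coefficients is required. For each of our vector fields,
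\[
\nabla^i(\sigma\phi)=\Lie_\sigma\nabla^i\phi+c*\nabla^{i-1}\phi+(\text{terms in }\nabla^l\phi,\ l\leq i-2),
\]
where $*$ denotes a contraction and $c$ involves at most two derivatives of $\sigma$. Applying this twice, we find that $\nabla^j\mathcal L\phi$ differs by a negligible operator from
\[
\mathcal M\phi=\sum_a(\Lie_a+\kappa_a)\Lie_a\nabla^j\phi+\Lie_e\nabla^j\phi+\sum_ac_a*\Lie_a\nabla^{j-1}\phi.
\]
The coefficients of $\mathcal M$ involve at most four derivatives of $u$, so they are bounded.

We compare $\nabla^j\mathcal L$ with $\nabla^j(\F_\delta(u))$ in local coordinates. Absorb the term $\delta^2\sum Y_i^2u$ into $G$. For an $x$-derivative $\partial^\alpha$ with $|\alpha|\leq j$, the chain rule gives
\begin{equation}\label{chain}
\partial^\alpha[G(t,x,U)]=\sum_{|\alpha-\gamma|\geq j-2}\binom\alpha\gamma\,\partial^\gamma[G_U(t,x,U)]\,\partial^{\alpha-\gamma}U+R_\alpha,
\end{equation}
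where $R_\alpha$ contains only derivatives of $U$ of order at most $j-3$. Here we use $j\geq5$, which ensures that no term has two factors of order at least $j-2$. The sum in \eqref{chain} has bounded coefficients, as $|\gamma|\leq2$. By the Leibniz rule, it is also the non-negligible part of $\partial^\alpha$ applied to the linearization of $G$, evaluated at $\phi=u$. Therefore
\[
0=\nabla^j(\F_\delta(u))=\mathcal Mu+\mathcal Nu+R,
\]
where $\mathcal N$ is negligible with bounded coefficients and $R$ is a combination of the $R_\alpha$. In particular, $\|\mathcal Nu\|\leq C(E_{j-1}+N)$.

Each term of $R$ is a bounded function times a product $\prod\partial^{\alpha_i}U$ with $|\alpha_i|\leq j-3$ and $\sum|\alpha_i|\leq j$. If the product is empty, the term is $O(|U|)$, because $G(t,x,0)=0$. Factors of order at most $3$ are bounded. If two or more factors have higher order, they are derivatives of $\partial^3U$ of total order at most $j-6$, and we apply the Gagliardo-Nirenberg product inequality on $L$ to the bounded function $\partial^3U$. In all cases, $\|R(t)\|_{L^2(L)}\leq C\|U(t)\|_{H^{j-3}(L)}$. So $\|R\|\leq C(E_{j-1}+N)$. Since $\|\mathcal M(u-v)\|\leq CN$, the claim follows.

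\emph{Step 2.} The tensor $T$ vanishes on $\partial Q$. Integration by parts gives
\[
\int\langle(\Lie_a+\kappa_a)\Lie_aT,T\rangle\,\nu=-\int\langle D_aT+S_aT,\,D_aT-S_aT\rangle\,\nu=\|S_aT\|^2-\|D_aT\|^2.
\]
Likewise, $|\int\langle\Lie_eT,T\rangle\,\nu|\leq C\delta^2\|T\|^2$. For the fields $\delta Y_i$ we have $\|S_aT\|^2\leq C\delta^2\|T\|^2$. Choose $\delta_0$ so that these contributions add up to at most $\|T\|^2$.

The tensor $\nabla^jv$ is symmetric up to terms of order at most $j-2$. So its contraction with $\sigma_a$, $1\leq a\leq\ell$, in any slot equals $\Lie_a\nabla^{j-1}v$ up to terms of order at most $j-1$ with bounded coefficients. Hence $\int I(T)\,\nu\leq CE_{j-1}^2$. Pairing \eqref{step1} with $T$ and using that $u$ is $k$-controlled, we obtain
\[
\sum_a\|D_aT\|^2\leq2\|T\|^2+CE_{j-1}^2+C(E_{j-1}+N)\|T\|.
\]
The flow of $Z$ preserves $\nu$ and crosses $Q$ in unit time. The Poincar\'e inequality along its trajectories gives $\|D_0T\|^2\geq\pi^2\|T\|^2$. As $\pi^2>2$, we conclude that $E_j\leq C(E_{j-1}+N)$. By induction,
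\[
E_k\leq C(E_4+N).
\]

\emph{Step 3.} Let $\mathcal X=H^2([0,1];H^{k-2}(L))$. The equation $u_{tt}=G(t,x,U)$ and Moser's composition estimate give $\|u\|_{\mathcal X}\leq C(E_k+N)$. Since $k-2=m+n$, the space $\mathcal X$ embeds compactly in $C^1([0,1];C^m(L))$. By Ehrling's lemma, for every $\eta>0$,
\[
E_4\leq\eta\|u\|_{\mathcal X}+C_\eta\|u\|_{C^0}+CN.
\]
Lemma~\ref{maxprinciple} with $u'=0$ gives $\|u\|_{C^0}\leq CN$. Taking $\eta$ small, we get $\|u\|_{\mathcal X}\leq CN$. This bounds all derivatives of $u$ of order at most $m$ that contain at most one $t$-derivative. Differentiating $u_{tt}=G(t,x,U)$ bounds the others, by induction on the number of $t$-derivatives.
\end{proof}

\section{Geodesics}

\subsection{Existence}\label{existence}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{control} to $u=0$ with $k=n+10$, and Proposition~\ref{estimate} with $m=8$. We obtain $\epsilon_1<\epsilon_*$ and $C_0$ such that, for small $\delta>0$ and $\|f\|_{C^{n+12}}\leq1$, every smooth solution of $\F_\delta(u)=0$ with boundary values $f$ and $|u|_7\leq\epsilon_1$ satisfies
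\begin{equation}\label{low}
|u|_7\leq\|u\|_{C^8}\leq C_0\|f\|_{C^{n+12}}.
\end{equation}
Assume the right hand side is at most $\epsilon_1/2$. Fix $\delta$, and consider the set of $s\in[0,1]$ for which there is a smooth solution with boundary values $sf$ and $|u|_7<\epsilon_1$. This set contains $0$. It is open by the implicit function theorem and Schauder theory \cite[Chapter 6]{GT}, since the linearization is elliptic with no term of order zero. It is closed by \eqref{low} and elliptic regularity. So there is a smooth solution $u^\delta$ with boundary values $f$, and it satisfies \eqref{low}.

As $\delta\to0$, a subsequence of the $u^\delta$ converges in $C^7$ to a solution $u$ of \eqref{bvp} with $|u|_7\leq C_0\|f\|_{C^{n+12}}$. Lemma~\ref{maxprinciple} gives the uniqueness statement. Moreover, Proposition~\ref{estimate} shows the following for every $m\geq8$.
\begin{itemize}
\item[$(*)$] If all functions in a $C^7$ neighborhood of $u$ are $(m+n+2)$-controlled by some $(g,K)$, then $u\in C^{m-1}$ and $\|u\|_{C^{m-1}}\leq C\|f\|_{C^{m+n+4}}$, with $C$ as in Proposition~\ref{estimate}.
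\end{itemize}
Given $m$, Proposition~\ref{control} applied to $0$ shows that the hypothesis of $(*)$ holds, with $(g,K)$ independent of $f$, once $\|f\|_{C^{n+12}}$ is small enough. This proves \ref{maina}.

If the geodesic defined by $u$ has no saddles, apply Proposition~\ref{control} to $u$ itself. Then $(*)$ applies for every $m$, so $u$ is smooth. Finally, suppose $\Lambda_0\cap\Lambda_1$ consists of two points. Critical points are stationary, so the Hamiltonian has at most two of them. They are its maximum and minimum, and neither is a saddle. This proves \ref{mainb}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{milnor}]
By \cite[Theorem 1.2]{SY1}, a smooth geodesic of matching cycles connects $\Gamma_0$ and $\Gamma_1$. Its Hamiltonian is an $O_n(\R)$ invariant function on $S^n$. At the two poles, the Hessian is a multiple of the round metric. Any other critical point lies on a critical orbit of codimension one, so the Hessian there has rank at most one. Thus there are no saddles, and Theorem~\ref{main} applies.
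\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp} \ref{sharpa}]
Take $\Gamma_t=\Lambda$, so $\hh=u_t$. Then $w$ and $\sigma_1,\dots,\sigma_\ell$ are linear in $d_xu_t$. For a fixed time independent metric $g$, it follows that $|S_aT|\leq Cj|u|_7|T|$ on tensors of rank $j$, with $C$ independent of $j$. So $u$ is $j$-controlled by $(g,0)$ whenever $j|u|_7\leq c_1$, for a fixed $c_1>0$. By \eqref{low}, statement $(*)$ applies as long as $m+n+2<c_1/(C_0\epsilon)$.
\end{proof}

\subsection{Saddles}\label{saddles}

\begin{proof}[Proof of Theorem~\ref{stable}]
If there are no saddles, stability follows from $(*)$. Conversely, suppose $(\Gamma_t)$ is stable and has a saddle $q$.

Given smooth $f$, let $u^s$ be the potential with boundary values $sf$. For each $k$, the functions $u^s/s$ are bounded in $C^k$ as $s\to0$. A subsequence converges in $C^{k-1}$ to a solution of $\mathcal L_0v=0$ with boundary values $f$. By Lemma~\ref{maxprinciple}, $v$ does not depend on $k$. So the Dirichlet problem for
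\[
\mathcal L_0=\partial_t^2+\sum_{a\geq1}(\sigma_a+\kappa_a)\sigma_a
\]
has a smooth solution for all smooth data.

The fields $\sigma_a$, $a\geq1$, vanish at $q$. Hence the $j$-jet of $v(t,\cdot)$ at $q$ satisfies a linear second order ordinary differential equation in a finite dimensional space. Its Dirichlet problem is solvable for all data, and is therefore uniquely solvable. Consequently, if $f$ vanishes near $q$, then $v(t,\cdot)$ vanishes to infinite order at $q$.

Use polar coordinates $x=r\vartheta$ centered at $q$, and write $h-h(q)=r^2\hat h(r,\vartheta)$ with $\hat h$ smooth up to $r=0$. Since the Hessian is indefinite, it has a null direction $\vartheta_0$ that is not in its kernel. At $(0,\vartheta_0)$ we have $\hat h=0$ and $\partial_\vartheta\hat h\neq0$. So near this point, $\{\hat h=0\}$ is a smooth hypersurface $Y$ with coordinates $(r,y)$, where $y$ lies in a ball in $\R^{n-2}$. The $\sigma_a$ vanish at $q$ and are tangent to $Y$, so on $Y$ they are smooth combinations of $r\partial_r$ and $\partial_y$. Also, $|dh|$ is comparable to $r$ on $Y$. By \eqref{symbol}, $\mathcal L_0$ restricts to an operator on $[0,1]\times Y$ that is uniformly elliptic with bounded coefficients in the coordinates $(t,\log r,y)$.

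Take $f_0=f_1\geq0$ vanishing near $q$ and positive at some point of $Y$. Then $v\geq0$ by Lemma~\ref{maxprinciple}, and $v$ is positive somewhere in the interior of $[0,1]\times Y$. The Harnack inequality \cite[Chapter 9]{GT}, iterated along the $\log r$ axis, gives $v(\frac12,r,0)\geq cr^M$ for some $c,M>0$ and all small $r$. This contradicts the vanishing to infinite order.
\end{proof}

\subsection{A barrier}\label{barrier}

From now on $n\geq2$ and $\Gamma_t=\Lambda$ is constant. We identify $\Lambda$ with $L$, and a neighborhood of it with a disk bundle in $T^*L$. The next lemma uses the observation of \cite{SY2} that the level sets of the Hamiltonian of a geodesic sweep out special Lagrangians.

\begin{lemma}\label{confine}
Let $\phi\geq0$ be a smooth function on $L$ that is sufficiently small in $C^2$. Let $(\Lambda_t)$ be any $C^2$ geodesic with $\Lambda_0=\Lambda$ and $\Lambda_1\subset\{|\xi|^2\leq\phi(x)\}$. Then $\Lambda_t\subset\{|\xi|^2\leq\phi(x)\}$ for all $t$. If $\phi(q)=0$, then $q$ is a critical point of the Hamiltonian, and $T_q\Lambda_t$ is the graph of a symmetric matrix of norm at most $C\|\phi\|_{C^2}^{1/2}$.
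\end{lemma}

\begin{proof}
Call a Lagrangian plane \emph{imaginary} if $\beta$ vanishes on it. A submanifold with imaginary tangent planes is calibrated by $\pm\imaginary\Omega$, and hence minimal, for a fixed metric conformal to the K\"ahler metric \cite{HL}. We take Hessians in this metric. At a point of $\Lambda$, the Hessian of $|\xi|^2$ is nonnegative with kernel $T\Lambda$, so its trace on every imaginary plane is positive. By compactness, there is $r>0$ such that for $\phi$ small in $C^2$, the Hessian of
\[
\varphi=|\xi|^2-\phi(x)
\]
has positive trace on all imaginary planes over $\{|\xi|\leq r\}$. Put $\tau=r^2/2$ and assume $\phi<\tau$. Extend $\min(\varphi,\tau)$ by the constant $\tau$ to a continuous function $\bar\varphi$ on $X$. Let
\[
m(x)=\max_t\bar\varphi(\Psi_t(x)),\qquad x\in L.
\]
At a critical point of $h$ we have $m\leq0$, since such a point is stationary.

We claim that the maximum of $m$ on a level set of $h$ cannot lie in $(0,\tau)$. Otherwise it is attained at some $(t,x)$ with $0<t<1$ and $dh_x\neq0$. By \eqref{hor} and \eqref{velocity}, near this point the corresponding level set of $\hh$ is immersed in $X$ as a $C^2$ submanifold with imaginary tangent planes. The function $\varphi$ is strictly subharmonic on it and has an interior maximum, which is absurd.

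Hence $h(\{m>0\})=h(\{m=\tau\})$. The left side is open in $\R$, because $\{m>0\}$ is an open set of regular points. The right side is compact. So both are empty, which proves the first assertion.

The projection $\Lambda_t\to L$ is homotopic to a diffeomorphism, so it is onto. If $\phi(q)=0$, it follows that $q\in\Lambda_t$ for all $t$. Thus the velocity at $q$ is tangent to $\Lambda_t$, and $dh_q=0$. The bound on $T_q\Lambda_t$ follows from $\phi(x)\leq C\|\phi\|_{C^2}|x-q|^2$.
\end{proof}

\subsection{Resonance}\label{resonance}

Let $\mathcal B(x,\partial_xu,\partial^2_xu)\,dx$ be the pullback of $\beta$ to the graph of $d_xu$. As a function of the Hessian $A=\partial_x^2u$, the coefficient $\mathcal B$ is a linear combination of minors. Put $p=\partial_xu_t$. The equation $Z\hh=0$ says that $du_t\wedge\iota^*\beta=0$. Where $u_{tt}\neq0$, this means that $\mathcal B$ vanishes at $A-p\otimes p/u_{tt}$. Since minors are affine in rank one directions, $\F(u)=0$ takes the form
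\begin{equation}\label{graph}
u_{tt}=B^{ij}(x,\partial_xu,\partial_x^2u)\,u_{ti}u_{tj},\qquad B^{ij}=\frac{\partial\log\mathcal B}{\partial A_{ij}}.
\end{equation}

Fix $q\in\Lambda$, and choose coordinates $x$ centered at $q$ that are orthonormal at $q$ for $\cos\theta$ times the induced metric. The fiber at $q$ is tangent to $ie^{-i\theta}T_q\Lambda$, so $\mathcal B(0,0,A)$ is a positive multiple of $\real\big(e^{i\theta}\det(1-ie^{-i\theta}A)\big)$. If $A$ is supported in its upper left $2\times2$ block $A'$, this gives
\begin{equation}\label{normal}
\mathcal B(0,0,A)=\text{const}\cdot(1-\det A').
\end{equation}

\begin{proof}[Proof of Theorem~\ref{sharp} \ref{sharpb}]
Let $k$ be large, and let $\psi$ be a fixed cutoff function equal to $1$ near $q$. Put
\[
f=\psi\cdot\big(\tan(\pi/k)\,x_1x_2+P\big),
\]
where $P$ lies in the space $\mathcal P$ of polynomials with terms of degrees $3,\dots,k$. For small $P$ we have $\|f\|_{C^{n+12}}\leq C/k$. It suffices to show that for almost every small $P$, no $C^{k+1}$ geodesic connects $\Lambda$ to the graph of $df$.

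Suppose such a geodesic exists. Apply Lemma~\ref{confine} with $\phi=|df|^2$. Near $q$, each $\Lambda_t$ is the graph of $d_xu$, where $d_xu$ is $C^{k+1}$ in $(t,x)$, the functions $u$ and $d_xu$ vanish at $q$, and $|\partial_x^2u(t,q)|\leq C/k$. With this normalization $u$ satisfies \eqref{graph}, since both sides vanish at $q$. Let $u_j(t)$ be the term of degree $j$ in its Taylor expansion at $q$. Consider the model equation
\begin{equation}\label{model}
u_{tt}=B^{ij}(0,0,\partial_x^2u)\,u_{ti}u_{tj}.
\end{equation}
Comparing degrees in \eqref{graph}, we see that $u_2$ solves \eqref{model}. For $3\leq j\leq k$, the term $u_j$ solves the linearization of \eqref{model} at $u_2$, with an inhomogeneous term that is a smooth function of $u_2,\dots,u_{j-1}$ and their first time derivatives.

The Hessian $A(t)$ of $u_2$ satisfies $\ddot A=2\dot AB(0,0,A)\dot A$. This is the geodesic equation of a fixed connection near $0$ in the space of symmetric matrices. For large $k$, the path $A(t)$ lies in a fixed convex neighborhood of $0$ for this connection \cite{Wh}, so it is determined by its endpoints. By \eqref{normal}, for functions of $t,x_1,x_2$ equation \eqref{model} reads
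\[
(1-u_{11}u_{22}+u_{12}^2)u_{tt}+u_{22}u_{t1}^2-2u_{12}u_{t1}u_{t2}+u_{11}u_{t2}^2=0.
\]
Substituting $u=F(t)x_1x_2+a(t)x_1^k$ gives
\[
(1+F^2)\ddot F=2F\dot F^2,\qquad(1+F^2)\ddot a-2kF\dot F\dot a+k(k-1)\dot F^2a=0.
\]
These equations are solved by
\[
F(t)=\tan(\pi t/k),\qquad a(t)=\sec^k(\pi t/k)\sin(\pi t).
\]
Hence $u_2=F(t)x_1x_2$, independently of $P$. Moreover, the linearized equation in degree $k$ has the nonzero solution $a(t)x_1^k$, which vanishes at $t=0$ and $t=1$.

Solving the equations for $u_3,\dots,u_k$ successively, with zero initial values, defines a smooth map
\[
\mathcal P\to\mathcal P,\qquad\sum_j\dot u_j(0)\mapsto\sum_ju_j(1),
\]
which does not depend on $P$. Its differential is block triangular, and the last diagonal block annihilates $x_1^k$. So every point is critical, and by Sard's theorem the image has measure zero. But $P$ lies in the image.
\end{proof}

\subsection{Surfaces}\label{surfaces}

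Let $n=2$. At any point of $\Lambda$ we use the coordinates of Section~\ref{resonance}.

\begin{lemma}\label{planes}
Let $q$ be a critical point of the Hamiltonian $h$ of a $C^2$ geodesic starting at $\Lambda$. Suppose $T_q\Lambda_1$ is the graph of a symmetric matrix $A$ with $\det A\neq0$. Then $\det A<1$, and $\det\hess_qh$ is nonzero with the same sign as $\det A$.
\end{lemma}

\begin{proof}
By \eqref{normal} and $\beta\wedge\omega=0$, after scaling $\Omega$ by a positive constant we have $\beta=dx_1\wedge dx_2-d\xi_1\wedge d\xi_2$ at $q$. Identify $T_qX$ with $\C^2$ by $z=x+iR\xi$, where $R(\xi_1,\xi_2)=(\xi_2,-\xi_1)$. Then $\varsigma=\beta+i\omega$ equals $dz_1\wedge dz_2$ at $q$. Let $M_t$ be the complex linear extension of $d_q\Psi_t$, so $M_0=1$. Since $q$ is stationary, \eqref{hor} and its derivative at $q$ give
\[
\varsigma(M_ty,M_ty')=\varsigma(y,y'),\qquad\varsigma(\dot M_ty,M_ty')=i\hess_qh(y,y').
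\]
Thus $M_t=e^{itK}$, where $K$ is a real traceless matrix with $\det K=\det\hess_qh$.

On the other hand, $T_q\Lambda_1=(1+iRA)\R^2$, and $\det A\neq1$ by positivity. For invertible $M$, the matrix $M\bar M^{-1}$ depends only on the plane $M\R^2$. Taking its trace, we get
\[
\tfrac12\tr e^{2iK}=\frac{1+\det A}{1-\det A}.
\]
The left side exceeds $1$ if $\det K>0$, equals $1$ if $\det K=0$, and lies in $[-1,1]$ if $\det K<0$. The lemma follows.
\end{proof}

In particular, the plane $\{\xi=2x\}$, suitably oriented, is positive, but no geodesic of positive planes connects it to $\{\xi=0\}$. For $n=2$, this answers negatively a question in \cite[Section 1.3]{SY3}.

\begin{proof}[Proof of Theorem~\ref{surface}]
Choose a Morse function on $L$ that equals $x_1x_2$ near a point $q$, and let $f$ be a small multiple of it. Near $q$, the graph of $df$ is a plane $\{x=B_0\xi\}$ with $\det B_0<0$. Choose a smooth path of symmetric matrices $B_s$, $s\in[0,1]$, with $\det B_s<1$ and $B_1=\frac12\operatorname{Id}$. Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $r>0$, replace the piece $|\xi|\leq r$ of this plane by
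\[
\{x=\partial_\xi S\},\qquad S(\xi)=\tfrac12\langle B_{s(\xi)}\xi,\xi\rangle,\qquad s(\xi)=\chi\Big(\frac{\log|\xi|}{\log r}\Big).
\]
Call the result $\Lambda_1$. We have $\partial_\xi^2S=B_{s(\xi)}+O(1/|\log r|)$, and the new piece lies within distance $O(r)$ of $q$. At $q$, the form $\beta$ restricts to $\{x=B\xi\}$ as a positive multiple of $(\det B-1)\,d\xi_1\wedge d\xi_2$. So $\Lambda_1$ is an embedded positive Lagrangian for small $r$. Replacing $\chi$ by $\lambda\chi$, $\lambda\in[0,1]$, shows that $\Lambda_1\in\mathcal O$. It meets $\Lambda$ transversally, exactly at the critical points of $f$, and $T_q\Lambda_1=\{\xi=2x\}$.

Let $\psi$ be a cutoff function, fixed in advance, that equals $1$ near $q$ and vanishes near the other critical points of $f$. Over the support of $1-\psi$, the Lagrangian $\Lambda_1$ is the graph of a one-form $\alpha$. Put
\[
\phi=(1-\psi)|\alpha|^2+\psi\,(|df|^2+r).
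\]
Then $\Lambda_1\subset\{|\xi|^2\leq\phi\}$, the function $\phi$ is small in $C^2$, and it vanishes at all points of $\Lambda\cap\Lambda_1$ other than $q$.

Suppose a $C^2$ geodesic with Hamiltonian $h$ connects $\Lambda$ to $\Lambda_1$. All critical points of $h$ lie in $\Lambda\cap\Lambda_1$. By Lemma~\ref{planes}, $q$ is not critical. By Lemmas~\ref{confine} and~\ref{planes}, every other intersection point is a nondegenerate critical point of $h$, with the same Poincar\'e-Hopf index as it has for $f$. So the sums of the indices of $dh$ and $df$ differ by $1$. This is impossible, as both equal the Euler characteristic of $L$.

The same argument applies to every Lagrangian $C^\infty$ close to $\Lambda_1$. Indeed, the transverse intersection points persist, as do the signs of $\det A$ at these points, the inequality $\det A>1$ at the point near $q$, and the strict inequality $|\xi|^2<|df|^2+r$.
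\end{proof}

\end{document}
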